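# Sets of finite Mumford–Tate rank in mixed Shimura varieties, and integral points on torus torsors

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $M=\Gamma\backslash\mathcal D$ be a connected mixed Shimura variety with group $P$, unipotent radical $W$ and weight $-2$ part $U$. Let $\pi:M\to S$ be the projection to the pure Shimura variety of $G=P/W$. We use the conventions of [G1, §2]. In particular $P^{\rm ab}$ is an almost direct product of a split torus and a compact torus, which is no loss of generality. We say that $M$ is of *abelian type* if the adjoint datum of $G$ is that of a datum of Hodge type, and of *Kuga type* if $U=1$.

**Previous results.** Chen [C] proved that the Zariski closure of a sequence of special subvarieties with bounded test invariants is a finite union of special subvarieties. The bound is now known to be unnecessary: the mixed André–Oort conjecture follows from Pila–Shankar–Tsimerman [PST], Binyamini–Schmidt–Yafaev [BSY] and Gao [G1, G2].

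Beyond André–Oort, Pink [P2, Conj. 1.6] conjectured that a subvariety meeting a generalised Hecke orbit in a Zariski dense set is weakly special. Richard and Yafaev proved this for pure Shimura varieties of abelian type, together with a "hybrid" conjecture that also contains André–Oort [RY1, RY2]. They began the mixed case in [RY3]. The strongest result I know is announced by Richard [R]: both conjectures hold over $\overline{\mathbb Q}$ for varieties of Kuga type over a base of abelian type. (I have seen only the abstract of [R], and do not use it.)

**New results.** Define the *rank* of a set $\Sigma\subset M(\mathbb C)$ as
$$\sup\ \dim \mathrm{MT}(y_1,\dots,y_j)^{\rm der},$$
taken over all finite tuples of points of $\mathcal D$ above $\Sigma$. Here $\mathrm{MT}$ is the Mumford–Tate group in $P^j$. This notion is modelled on the hybrid orbits of [RY2].

Sets of special points have rank $0$. Generalised Hecke orbits have finite rank, since $\mathrm{MT}(y,\alpha y)\cong\mathrm{MT}(y)$ for any morphism $\alpha$ of Shimura data. Finite unions of sets of finite rank have finite rank.

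**Theorem A.** *Let $\Sigma\subset M(\mathbb C)$ have finite rank. Assume that*

*(a) $M$ is of abelian type, or*

*(b) $M$ is arbitrary and $\pi(\Sigma)$ consists of special points.*

*Then the Zariski closure of any union of weakly special subvarieties, each meeting $\Sigma$, is a finite union of weakly special subvarieties.*

Rank $0$ gives Chen's theorem without the bound. The following go beyond the results above.

- Case (a) proves Pink's conjecture, jointly with André–Oort, for **all** mixed Shimura varieties of abelian type and all complex points. This includes $U\ne1$, for instance the universal semiabelian variety.
- Case (b) strengthens André–Oort by a Mordell–Lang statement in **every** mixed Shimura variety, exceptional ones included.

The theorem does not cover non-special base points in exceptional Shimura varieties.

When $U\neq 1$, the fibres of $\pi$ are torus torsors over abelian varieties. In general they are not groups, so a new Diophantine theorem is needed. Let $p:X\to A$ be a torsor under $T=\mathbb G_m^r$ over an abelian variety. Call a closed subvariety $Z$ *homogeneous* if it is stable under a subtorus $T'$ and $Z/T'$ is isomorphic to an abelian variety. Then $Z/T'$ is finite étale over a coset in $A$. Call a subset of $X(\mathbb C)$ *integral* if it consists of $R$-points of a model of $X$ over a finitely generated ring $R\subset\mathbb C$.

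**Theorem B.** *The Zariski closure of an integral subset of $X$ is a finite union of homogeneous subvarieties.*

For algebraically trivial torsors this is the theorem of Faltings and Vojta on semiabelian varieties [V]. To my knowledge the general case is new. So is the following consequence, recorded in [X, §3] as following from Vojta's conjecture.

**Corollary C.** *Let $E/\mathbb Q$ be an elliptic curve in integral Weierstrass form, and let $d(P)$ be the denominator of $x(P)$. Only finitely many pairs $P\ne\pm Q$ of nonzero rational points satisfy $d(P)=d(Q)$.*

Sections 2–3 prove Theorem B by the method of Vojta, Faltings [F] and Bombieri, in a form influenced by Rémond [Ré]. Sections 4–6 reduce Theorem A to Theorem B by the Pila–Zannier method. There the point being studied is only a parameter of a definable family, so its height never has to be bounded.

## 2. A Vojta inequality without nefness

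In §§2–3 heights are absolute and logarithmic, and sums over places are normalised.

Let $V\subset\mathbb A^k$ be irreducible over $\overline{\mathbb Q}$, with no coordinate identically zero. Let $y_n\in V(\overline{\mathbb Q})$ be a generic sequence, meaning that each proper closed subset contains only finitely many terms. Assume $h_n=h(y_n)\to\infty$.

Consider families $(Y_\tau)_{\tau\in\mathcal T}$ of closed subsets of $V$, defined over $\overline{\mathbb Q}$, such that along a subsequence $y_n\in Y_n:=Y_{\tau_n}$ with $h(\tau_n)=o(h_n)$. Choose one of minimal fibre dimension $e$. Then $e\ge1$, since otherwise $h_n\ll h(\tau_n)+1$.

After passing to a subsequence, components, a finite cover and an open subset, we may assume that the total space and all fibres are irreducible and that $(y_n,\tau_n)$ is generic. The total space dominates $V$. Moreover:

**(Min)** For every $D$ there is $\eta>0$ such that, for large $n$, every polynomial of degree $\le D$ and height $\le\eta h_n$ vanishing at $y_n$ vanishes on $Y_n$.

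Otherwise we could add the coefficients of such polynomials to the parameters and lower $e$.

**Proposition 1.** *Fix $m\ge2$, $c\geq1$ and $\varepsilon>0$. Take terms of the sequence, relabelled $y_1,\dots,y_m$, with $h_1$ and all $h_{i+1}/h_i$ sufficiently large. Put $\mathbf Y=\prod Y_i$ and $\mathbf y=(y_i)$. Let $H>0$, and let $d_i$ be integers with $H\le d_ih_i\le2H$.*

*Let $\beta$ be a tuple of monomials, of degree $\le cd_i$ in the $i$-th block of variables, which maps $\mathbf Y$ birationally onto its image in projective space. Let $\xi:\mathbf Y\dashrightarrow\mathbb P^N$, with $N\le c$, be defined at $\mathbf y$. Assume:*

1. *$h(\xi(x))\le c\sum d_i(h(x_i)+1)$ on a dense open subset of $\mathbf Y$;*
2. *on a projective model resolving both maps, $\mathrm{vol}(\beta^*\mathcal O(1)-\xi^*\mathcal O(1))\ge c^{-1}\prod d_i^e$.*

*Then $h(\xi(\mathbf y))\le h(\beta(\mathbf y))+\varepsilon H$.*

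*Proof.* We have $h(\tau_i)+1\le\eta_0h_i$ with $\eta_0$ as small as we wish. Hence $\sum d_i(h(\tau_i)+1)\ll\eta_0H$.

*Step 1: local coordinates.* Choose $e$ general linear forms $z$. On $Y_i$ each coordinate $x_j$ satisfies an equation $f_j(z,x_j)=0$ which is monic and separable in $x_j$, with total degree equal to its degree in $x_j$. Its degree is bounded and its height is $O(h(\tau_i)+1)$. By (Min), its discriminant does not vanish at $z(y_i)$. So $\zeta=z-z(y_i)$ is a system of local parameters at $y_i$.

Write $x_j=x_j(y_i)(1+w)$. The equation becomes $w=g(\zeta,w)$, where $g$ has no constant term, no term $\mathrm{const}\cdot w$, and coefficients of height $O(h_i)$. Let $G_v\ge1$ bound these coefficients at $v$, enlarged by a constant factor at infinite places. Rescaling $w$ by $G_v$ and $\zeta$ by $G_v^2$, the implicit function theorem gives $|w|_v\le1$ for $|\zeta|_v<G_v^{-2}$.

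By Cauchy's estimates there are $R_{i,v}\geq 1$, with $\sum_v\log R_{i,v}\ll h_i$, such that the Taylor coefficients of any monomial $\mu$ satisfy
$$|\partial_\kappa\mu(\mathbf y)|_v\le 2^{\epsilon_v\deg\mu}\,|\mu(\mathbf y)|_v\prod_iR_{i,v}^{|\kappa_i|}.\tag{1}$$
Here $\epsilon_v$ is $1$ at infinite places and $0$ elsewhere.

*Step 2: an auxiliary function.* Let $s\to\infty$ with all other data fixed. Let $E_s$ be the space of functions on $\mathbf Y$ spanned by products of $s$ members of $\beta$, and choose a basis of such products. Then $\dim E_s\ll s^{me}\prod d_i^e$. By birationality, $E_s$ has codimension $o(s^{me})$ in $H^0(\beta^*\mathcal O(s))$.

By assumption 2, the tuples $F\in E_s^{N+1}$ proportional to $(\xi_\nu^s)_\nu$ therefore form a subspace of dimension $\gg\dim E_s$. This subspace is defined over a number field independent of $s$. It is cut out by the equations
$$F_\nu(x)\xi_{\nu'}(x)^s=F_{\nu'}(x)\xi_\nu(x)^s,$$
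where $x$ ranges over a dense set of points whose $z$-coordinates are roots of unity. These points have $h(x_i)\ll h(\tau_i)+1$, so by assumption 1 each equation has height $O(s\eta_0H)$.

Siegel's lemma [BG, §2.9] now gives a nonzero such $F$ whose coefficient vector has height $O(s\eta_0H)$. We may suppose $\xi_0(\mathbf y)\ne0$. Then $F_0\ne0$.

*Step 3: the index.* Fix $\sigma>0$. We claim that $\partial_\kappa F_0(\mathbf y)\ne0$ for some $\kappa$ with $\sum|\kappa_i|/(sd_i)<\sigma$.

Let $F^*$ be the norm of $F_0$ under $\mathbf Y\to(\mathbb A^e)^m$. It is a nonzero polynomial of multidegree $O(sd_i)$. Bounding its values on the unit polydisc at each place gives $h(F^*)\ll s\eta_0H$. Since $F_0$ divides $F^*$, failure of the claim means that $F^*$ has index $\ge\sigma$ at $z(\mathbf y)$ for the weights $sd_i$.

We use the arithmetic product theorem ([F, §3], [E]) in the following form. There is $D$, depending only on $m,e,\sigma$ and the constant in the multidegree, such that if all $d_i/d_{i+1}\ge D$ and the index is $\geq\sigma$, then some $z(y_i)$ lies on a hypersurface of degree $\le D$ and height at most
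$$D\Big(h(F^*)+\sum_j sd_j\Big)\Big/(sd_i)\ll D\eta_0h_i .$$
For small $\eta_0$ this contradicts (Min), proving the claim.

*Step 4.* Choose $\kappa$ of minimal weight with $\partial_\kappa F_0(\mathbf y)\ne0$. Since $F_\nu=F_0(\xi_\nu/\xi_0)^s$, the vector $(\partial_\kappa F_\nu(\mathbf y))_\nu$ is a nonzero multiple of $(\xi_\nu(\mathbf y)^s)_\nu$. By (1),
$$s\,h(\xi(\mathbf y))\le s\,h(\beta(\mathbf y))+O\big(s(\eta_0+\sigma)H\big)+o(s).$$
Choose $\sigma$ small, and then $\eta_0$. ∎

## 3. Proof of Theorem B

Write $X=L_1^\times\times_A\dots\times_AL_r^\times$, and let $t_l$ be the tautological section of $p^*L_l$. Give each $L_l$ a metric with translation-invariant curvature, and put $\lambda=(\log\|t_l\|^2)_l$.

In Appell–Humbert coordinates $(z,u)\in\mathbb C^g\times\mathbb C^r$ on the universal cover, $\lambda=2\,\mathrm{Re}\,u-\mathsf H(z,z)$, where $\mathsf H$ is a vector of Hermitian forms. Thus $\partial\lambda=du-\mathsf H(dz,z)$. For a smooth point $y$ of a closed subvariety $Y\subset X$, let $I_y\subset\mathbb C^{g+r}$ be the image of $T_yY$ under $(dz,\partial\lambda)$.

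**Lemma 2.** *If $\bigcap_yI_y\ne0$, then every smooth point of $Y$ lies on a positive-dimensional homogeneous subvariety of $Y$.*

*Proof.* Take $(v,w)\ne0$ in the intersection, and work in a small neighbourhood of the given point. For a local equation $f$ of $Y$, the function
$$(y,y')\mapsto df_y\big(v,\ w+\mathsf H(v,z(y'))\big)$$
on $Y\times Y$ is holomorphic in $y$, antiholomorphic in $y'$, and zero on the diagonal. So it vanishes identically. Hence all the constant vector fields $(v,w+\mathsf H(v,z(y')))$ are tangent to $Y$.

If $v=0$, or if $\mathsf H(v,z(y'))$ is not constant, we obtain a nonzero vertical constant field. Then $Y$ is stable under a nontrivial subtorus.

Otherwise let $B$ be the abelian subvariety generated by $p(Y)-p(Y)$. Its Lie algebra is spanned by the differences $z(y')-z(y'')$. So $v$ lies in the radical of $\mathsf H|_{\mathrm{Lie}B}$, which is the Lie algebra of an abelian subvariety $B'$. Over a coset of $B'$, the torsor $X$ is a semiabelian variety with linear coordinates $(z,u)$. The integral curve of our field is a translate of a one-parameter subgroup, and its Zariski closure is homogeneous. ∎

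**Proposition 3.** *Let $V\subset X$ be irreducible of positive dimension, with a dense set of points integral over a ring of $S$-integers of a number field $K$. Then the positive-dimensional homogeneous subvarieties of $V_{\mathbb C}$ are not all contained in a countable union of proper closed subsets of $V_{\mathbb C}$.*

*Proof.* Suppose they are. Every line bundle on $A$ is the restriction of a symmetric bundle on $A\times A^\vee$ to a slice $A\times\{q\}$. Enlarging $A$, we may thus assume that the $L_l$ are symmetric.

Choose a symmetric very ample $\mathcal M$ with all $\mathcal M\pm L_l$ very ample. Let $\theta,\varphi,\psi$ range over bases of sections of $\mathcal M$, $\mathcal M-L_l$, $\mathcal M+L_l$. Then $\iota=(\theta:\varphi t_l:\psi/t_l)$ is a $T$-equivariant immersion of $X$ in projective space. It satisfies $h(\iota(y))\ge|p(y)|^2-O(1)$, where $|\cdot|^2$ is the Néron–Tate height of $\mathcal M$.

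Discard the coordinates vanishing on $V$, and dehomogenise by one $\theta$. Apply §2 to a generic sequence of integral points. This gives a family $Y_\tau$ of dimension $e\ge1$, which we regard as closed in $X$. Put $m=e+1$.

*Step 1: compactification.* For a smooth projective fan $\Delta$, let $X_\Delta=X\times^TT_\Delta$. Choose $\Delta$ so that $\iota$ extends and so that, after shrinking $\mathcal T$, each closure $\overline Y_\tau$ meets each boundary stratum of codimension $j$ in dimension $\le e-j$.

Tevelev's argument shows that this is possible. For the generic fibre $Y$, choose $\Delta$ so that $t\mapsto t^{-1}\overline{\iota(Y)}$ extends to a map from $T_\Delta$ to the Hilbert scheme. Then the closure of $\{(t,x):tx\in Y\}$ in $T_\Delta\times X$ has fibres of dimension $\le e$ over $T_\Delta$. This closure is the preimage of $\overline Y$, which gives the bound.

Shrinking again, the $\overline Y_\tau$ form a flat family, so they have the same homology class.

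The isomorphisms $[a]^*L_l\cong L_l^{a^2}$ give finite self-maps $\delta_a$ of $X_\Delta$, lying over $[a]$ and given by $t\mapsto t^{a^2}$ on fibres. The rational cohomology of $X_\Delta$ is generated by $H^1(A)$ and the boundary divisors. So $\delta_a^*=a^j$ on $H^j$, and $\delta_{a*}[\overline Y_\tau]=a^{2e}[\overline Y_\tau]$.

Let $\widetilde X\to X_\Delta^m$ be a smooth projective toric modification on which each $t_{il}/t_{jl}$ ($i\ne j$) has disjoint zero and polar divisors. The indices $i,j$ refer to the factors. Let $D_{ijl}$ be the polar divisor.

If a cycle meets all strata properly, the boundary part of its preimage in $\widetilde X$ has smaller dimension. So its strict transform represents its pullback class. Let $[\widetilde Y]$ be the class of the strict transform of $\overline Y_\tau^m$. It follows that, for any $\tau_1,\dots,\tau_m$ and $\Phi=\prod\delta_{a_i}$, the image cycle of $\prod Y_{\tau_i}$ in $\widetilde X$ has class
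$$\Big(\prod a_i^{2e}\Big)[\widetilde Y].\tag{2}$$

*Step 2: positivity.* Let $b_i:\widetilde X\to A$ be the projections, and put
$$D=\sum_{i\ne j,\,l} D_{ijl},\quad B_+=\sum_i b_i^*\mathcal M,\quad B_-=\sum_{i<j}(b_i-b_j)^*\mathcal M,\quad \mathcal I=\sum_i\mathrm{pr}_i^*\iota^*\mathcal O(1).$$

By our supposition, a very general $Y=Y_\tau$ has a smooth point lying on no positive-dimensional homogeneous subvariety of $V$. By Lemma 2, $\bigcap_{i\le m}I_{y_i}=0$ on a nonempty analytic open subset of $Y^m$.

Let $F$ be a general fibre of the map $(b_i-b_j)_{i<j}$ on $\widetilde Y$ which meets this open set, and let $f=\dim F$. Along $F$ the bundles $b_i^*L_l-b_j^*L_l$ are flat. So $t_{il}/t_{jl}$ is locally a map to $\mathbb P^1$, defined up to a rotation. The pulled-back Fubini–Study form is semipositive and represents $D_{ijl}|_F$.

The sum of these forms has kernel $\bigcap I_{y_i}$ at a general point $(y_i)$ of $F$. It is therefore positive somewhere, and $D^f\cdot F>0$. Hence
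$$B_-^{me-f}D^f[\widetilde Y]>0,\qquad B_-^{me-f+1}[\widetilde Y]=0.$$

Put $\mathcal N=qD+B_++CB_-$ and consider the integer
$$\big(\mathcal N^{me}-me\,\mathcal N^{me-1}\cdot2\mathcal I\big)[\widetilde Y].\tag{3}$$
It is a polynomial of degree $\le me-f$ in $C$. The coefficient of $C^{me-f}$ is a polynomial in $q$ with leading term $\binom{me}{f}q^fB_-^{me-f}D^f[\widetilde Y]$. Choose $q$ large and then $C\ge qr$ large, so that (3) is at least $1$.

For large $C$, the class $\mathcal N$ is also nef. Indeed, for any $\epsilon>0$,
$$|\mathsf H(z_i,z_i)-\mathsf H(z_j,z_j)|\le\epsilon(|z_i|^2+|z_j|^2)+C_\epsilon|z_i-z_j|^2.$$
So $\epsilon B_++C'B_-\pm(b_i^*L_l-b_j^*L_l)$ is nef for large $C'$. The effective divisors $D_{ijl}$ and $D_{jil}$ are disjoint, and their classes differ by $b_i^*L_l-b_j^*L_l$. Hence $D_{ijl}+\epsilon B_++C'B_-$ is nef, and we sum over $i,j,l$.

By Siu's inequality and (2), the volume of $\Phi^*(\mathcal N-2\mathcal I)$ on a model of $\prod Y_{\tau_i}$ is at least $\prod a_i^{2e}$. This holds for all $a_i$ and $\tau_i$, with the same $q$ and $C$.

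*Step 3: heights.* Put $d_i=a_i^2$. Let $\beta_{ijl}$ be the tuple of all monomials
$$\theta(b_i)^{d_i}\theta'(b_j)^{d_j}\quad\text{and}\quad(\varphi(b_i)t_{il})^{d_i}(\psi(b_j)/t_{jl})^{d_j}.$$
It generates $d_ib_i^*\mathcal M+d_jb_j^*\mathcal M+\Phi^*D_{ijl}$. Form two Segre products:

- $\beta$ is the product of $q$ copies of each $\beta_{ijl}$, of $1+2(m-1)(C-qr)$ copies of each tuple $(\theta(b_i)^{d_i})_\theta$, and of each $\iota(y_i)$ once;
- $\xi$ is the product of $C$ copies of each tuple $(\theta(a_ib_i+a_jb_j))_\theta$ with $i<j$, and of the tuples of $2d_i$-th powers of the coordinates of $\iota(y_i)$.

By the parallelogram law, $\beta^*\mathcal O(1)-\xi^*\mathcal O(1)$ is numerically $\Phi^*(\mathcal N-2\mathcal I)+\mathcal I$. This gives assumption 2 of Proposition 1. Assumption 1 follows from quadraticity of the Néron–Tate height. The constant $c$ does not depend on the $a_i$ or $\tau_i$.

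Let $\lambda_v=(\log\|t_l\|_v)_l$ for an adelic metric. After enlarging $S$, it vanishes at our points for $v\notin S$. The vectors $p(y_n)/\sqrt{h_n}\in A(K)\otimes\mathbb R$ and $\lambda_v(y_n)/h_n$ are bounded, so we may assume that they converge.

Choose $y_1,\dots,y_m$ far out in the sequence, as in Proposition 1. Then choose $H$ very large and put $a_i=\lceil\sqrt{H/h_i}\rceil$. The quantities
$$|a_ib_i-a_jb_j|^2,\qquad |d_i\lambda_v(y_i)-d_j\lambda_v(y_j)|,\qquad d_i,\qquad h_i$$
are all at most $\epsilon'H$, with $\epsilon'$ as small as we wish. Therefore
$$h(\beta(\mathbf y))\le(1+2(m-1)C)\sum d_i|b_i|^2+O(\epsilon'H),$$
$$h(\xi(\mathbf y))\ge2(m-1)C\sum d_i|b_i|^2+2\sum d_ih_i-O(\epsilon'H).$$
So $h(\xi(\mathbf y))-h(\beta(\mathbf y))\ge mH-O(\epsilon'H)$. This contradicts Proposition 1 with $\varepsilon=1$. ∎

**Theorem B over number fields.** Let $V$ be irreducible of positive dimension with dense integral points. We show that $V$ is homogeneous, by induction on $\dim X$. We may assume that $p(V)$ lies in no proper coset. There are only countably many subtori and abelian subvarieties, so Proposition 3 leaves two cases.

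In the first case, $T'y\subset V$ for a fixed subtorus $T'\ne1$ and a dense set of $y$. Then $V$ is $T'$-stable, and we pass to $X/T'$.

In the second case, a dense set of points lies on abelian varieties $Z\subset V$ which have a fixed degree $N$ over cosets of a fixed $B\ne0$. The $L_l^N$ are trivial on these cosets. Homogeneity can be tested in $X/T[N]$, so we may assume that the $L_l$ are trivial on them.

The class of $L_l|_{B+b}$ is an affine function of $b$ vanishing on $p(V)$, hence on $A$. So $X$ is the pullback of a torsor $X'$ over $A/B$. Each $Z$ is complete, so it is a fibre of $X\to X'$. Thus $V$ is a preimage from $X'$, and induction applies.

**Theorem B in general.** By induction on $\dim X$, it suffices to show that an irreducible $V\ne X$ with dense integral points lies in a proper homogeneous subvariety.

Take $R$ normal, with all endomorphisms of $A$ defined over $R$. By the specialisation theorems of Néron and Serre ([S1, §§10.6, 11.1], [N]), there is a specialisation $R\to\overline{\mathbb Q}$ which preserves $\mathrm{End}A$, is injective on $A(R)$, $A^\vee(R)$ and $R^\times$, and keeps $V\neq X$. By the number field case, a dense set of our points specialises into a single proper homogeneous $Z$.

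If $p(Z)$ is a proper coset, a nonzero endomorphism is constant on it. By injectivity it is constant on $p(V)$, and we are done.

Otherwise there is a character $\chi\ne0$ of $T$ such that $L^\chi$ specialises to the trivial bundle and $t^\chi$ is constant on $Z$. By injectivity on $A^\vee(R)$, the bundle $L^\chi$ is trivial. By injectivity on $R^\times$, the function $t^\chi$ is constant on $V$. The components of its level sets are homogeneous. ∎

**Proof of Corollary C.** On $E^2$ let $D_1=0\times E$, $D_2=E\times0$ and $L=\mathcal O(D_1-D_2)$. Let $V\subset L^\times$ be the closure of the graph of the canonical rational section. Pairs with $d(P)=d(Q)$ give integral points of $V$, and $V$ is not homogeneous.

A homogeneous curve in $V$ through such a point is not vertical. So it lies over a coset on which $D_1$ and $D_2$ cut out the same divisor. That coset is the graph of an automorphism of $E$. If it has infinitely many rational points, the automorphism is $\pm1$. ∎

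## 4. Counting Hecke translates

Fix a faithful representation $P\subset\mathrm{GL}_n$. Let $K\subset P(\mathbb A_f)$ be a principal congruence subgroup of level divisible by $15$. We may take $\Gamma=P(\mathbb Q)_+\cap K$. Write $[y,q]$ for points of the adelic Shimura variety, and $[y]=[y,1]$. We use canonical models and their functoriality [P1, Ch. 11].

Let $\mathcal F\subset\mathcal D$ be the fundamental set of [G1, §10]. It lies over a finite union of Siegel sets, and its real unipotent coordinate is bounded. We quote the following results.

**(Q1)** [G1, §10 and Thm. 1.2] The uniformisation is definable on $\mathcal F$ in $\mathbb R_{\rm an,exp}$. Maximal irreducible algebraic subsets of the preimage of a subvariety have weakly special image.

**(Q2)** [G1, Thm. 12.2] A Hodge generic subvariety is the preimage, under a quotient Shimura morphism, of a subvariety in which the positive-dimensional weakly special subvarieties are not dense.

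**(Q3)** [O, Thm. 1.1] A rational element of a reductive group which carries a point of a fixed Siegel set into that set has height polynomially bounded in its denominator and determinant.

**(Q4)** Let $z\in\mathcal F$ be special, with Hodge cocharacter $\mu_z$, and let $d$ be the degree of $[z]$ over $\mathbb Q$. Then the matrix $d\mu_z$ has algebraic entries of bounded degree and multiplicative height $\ll d^{O(1)}$.

For pure adjoint data, (Q4) combines [PST, Thm. 1.2], [BSY, Thm. 1] and [DO, Thm. 1.4]. In general the central part of $d\mu_z$ is constant. The unipotent coordinate is rational and bounded, with denominator $\ll d^{O(1)}$ by [G1, §13] and [G2].

For a subvariety $V\subset M$, let $V^\circ$ be the complement in $V$ of the Zariski closure of the union of its positive-dimensional weakly special subvarieties.

**Lemma 4.** *For every $\epsilon>0$, uniformly in $y\in\mathcal D$, there are only $O(N^\epsilon)$ points $[y,q]\in V^\circ$ such that $q,q^{-1}\in P(\mathbb A_f)$ have denominator $\le N$.*

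*Proof.* Conjugating by $\Gamma$, we may assume $y\in\mathcal F$. Such a point equals $[\gamma y]$, with $\gamma\in P(\mathbb Q)\cap Kq^{-1}$ and $\gamma y\in\mathcal F$. By (Q3), the reductive part of $\gamma$ has height $\ll N^{O(1)}$. The real unipotent coordinates of $y$ and $\gamma y$ are bounded, so the same holds for $\gamma$.

Apply [HP, Cor. 7.2] to the definable family, with parameter $y$, of the sets
$$\{(\gamma,\gamma y):\gamma\in P(\mathbb R)_+,\ \gamma y\in\mathcal F,\ [\gamma y]\in V\}.$$
That result says that if the bound fails, there is a semialgebraic path $\gamma(t)$ in one of these sets, with $\gamma(t)y$ nonconstant and starting at one of the counted points. By (Q1) that point is not in $V^\circ$, a contradiction. ∎

## 5. Galois images

Let $s$ be a point of a mixed Shimura datum. Write $P_s=\mathrm{MT}(s)=W_s\rtimes G_s$, with weight $-2$ part $U_s$. Put $H=G_s^{\rm der}$ and $\mathfrak h=\mathrm{Lie}H$. Then $P_s^{\rm der}=W_s\rtimes H$. Fix lattices in all Lie algebras.

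Suppose $G_s$ has a representation $E_s$ of Hodge type $\{(-1,0),(0,-1)\}$ which contains $W_s/U_s$ and on which $\mathfrak h$ acts faithfully. Then $E_s=H_1(B,\mathbb Q)$ for an abelian variety $B$.

Let $K_s\subset P_s(\mathbb A_f)$ be a small level, and $k$ a finitely generated field of definition of $[s]$. In the tower of all levels, $\sigma[s,1]=[s,\rho(\sigma)]$ for a homomorphism $\rho:\mathrm{Gal}_k\to K_s$.

Fix $J\ge1$. Let $\Theta\subset P_s^{\rm der}(\mathbb A_f)$ be the closed group generated by the commutators $[\rho(\sigma)^J,\rho(\sigma')^J]$. Let $\mathfrak u_p$ be the set of logarithms of the topologically unipotent elements of $\Theta\cap P_s(\mathbb Q_p)$.

**Proposition 5.** *There is an integer $m_0\geq1$ such that for every prime $p$:*

1. *$\mathfrak u_p\supset m_0\mathrm{Lie}(W_s)_{\mathbb Z_p}$;*
2. *the non-unital $\mathbb Z_p$-algebra generated by $\mathfrak u_p\cap\mathfrak h_{\mathbb Q_p}$ in $\mathrm{End}(E_s\otimes\mathbb Q_p)$ contains $m_0\mathfrak h_{\mathbb Z_p}$.*

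*Proof. Reductions.* Spread $[s]$ out over a variety with function field $k$. By [S1, §10.6], some closed point has the same $\ell$-adic image. Transport $s$ along a path to a point $s'$ above it. Then $\mathrm{MT}(s')$ contains the connected monodromy group, so it equals $P_s$ by [G1, Thm. 8.1]. The Galois image for $s'$ lies in that for $s$. So we may assume that $k$ is a number field, which we enlarge freely.

The kernel of $G_s$ on $E_s\oplus U_s$ is central in $P_s$ and meets $P_s^{\rm der}$ in a finite group. At the cost of changing $m_0$, we work modulo this kernel. The $G_s$-component of $\rho$ is then the action on the torsion of $B\times\mathbb G_m$.

*Part 1.* Modulo $[W_s,W_s]$, the point $s$ gives a point on a product of an abelian variety and a torus, whose abelian part is an isogeny factor of $B$. Since $s$ is Hodge generic, this point generates a Zariski dense subgroup. By the Kummer theory of Ribet and Bertrand [B], its Kummer map over the torsion field of $B\times\mathbb G_m$ has open image in the adelic Tate module. Taking commutators, $\mathrm{im}\,\rho\cap W_s(\mathbb A_f)$ is open.

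For a Frobenius element $g$, the determinant of $g^J-1$ on $W_s^{\rm ab}$ is a nonzero rational number, independent of $p$ away from the residue characteristic. Use two residue characteristics. It follows that $\Theta\cap W_s(\mathbb A_f)$ has open image in $W_s^{\rm ab}(\mathbb A_f)$, and hence is open.

*Part 2.* By the openness just proved, $\mathrm{im}\,\rho\cap G_s(\mathbb A_f)$ has finite index in the Galois image for $B$. By Serre's independence theorem [S2], it contains a product $\prod_pC_p$ of finite index. Let $\mathfrak c_p$ be the derived Lie algebra of $C_p$. Let $\Omega$ be the reduction of $C_p$ modulo $p$, and $\Omega^+$ the subgroup generated by its elements of order $p$.

Let $E_i$ be the absolutely irreducible constituents of $E_s$ under $G_s$, defined over a number field $F$. We prove two claims.

**(i)** *The $E_i$ are absolutely irreducible under $\mathfrak c_p$. If $E_i\cong E_j$ under $\mathfrak c_p$, then $E_i\cong E_j$ under $\mathfrak h$.*

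Irreducibility follows from Faltings' semisimplicity and endomorphism theorems. Suppose $E_i\cong E_j$ under $\mathfrak c_p$, with dimension $\nu$. Then $E_i\cong E_j\otimes\chi$ under $\mathrm{Lie}\,C_p$, where $\chi$ is $1/\nu$ times the character of $\det E_i/\det E_j$.

Compare Hodge–Tate weights at all embeddings of $k$. For each $\tau:F\to\mathbb C$, the Hodge types of $\tau E_i$ are those of $\tau E_j$ shifted by $(k_\tau,-k_\tau)$, with $k_\tau\in\mathbb Z$. The integers $\nu k_\tau$ give the type of $\det E_i/\det E_j$. So the $k_\tau$ define a polarisable $F$-Hodge structure $\chi'$ of rank one with $\chi'^{\,\nu}\cong\det E_i/\det E_j$.

Now $E'=E_j\otimes_F\chi'$ has the Hodge types of $E_i$, so it is the homology of an abelian variety $B'$. By Deligne, the Galois Lie algebra of $B\times B'$ lies in its Mumford–Tate Lie algebra. Hence $\chi'$ restricts to $\chi$, and $E'\cong E_i$ under an open Galois subgroup. By Faltings, $E'\cong E_i$ as Hodge structures. This proves (i).

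**(ii)** *For large $p$, the same assertions hold for the $E_i$ modulo a prime above $p$, with $\Omega^+$ in place of $\mathfrak c_p$. Moreover $\Omega^+$ is perfect.*

By [MW], for large $p$ the module $B[p]$ is semisimple with commutant $\mathrm{End}(B)/p$ over all extensions of $k$ of a given bounded degree. So each $E_i$ stays absolutely irreducible under subgroups of $\Omega$ of bounded index.

By [LP, Thm. 0.2], a finite linear group in characteristic $p$ with no nontrivial normal $p$-subgroup has a normal subgroup of bounded index which is an extension of a product of simple groups of Lie type in characteristic $p$ by an abelian group of order prime to $p$. Applied to $\Omega^+$, this shows that $\Omega^+$ is perfect. Applied to $\Omega$, it shows that $\Omega/\Omega^+$ has an abelian subgroup $\Omega'$ of bounded index.

By Clifford theory, $E_i|_{\Omega^+}$ is isotypic, so its commutant over $\overline{\mathbb F}_p$ is a matrix algebra $\mathrm M_a$. The group $\Omega'$ acts on it, and subgroups of bounded index fix only scalars. Lifts of elements of $\Omega'$ to $\mathrm{GL}_a$ commute up to $a$-th roots of unity, so their $a$-th powers are scalar. The image of $\Omega'$ thus has bounded order. Its kernel fixes all of $\mathrm M_a$, which forces $a=1$.

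If $E_i\cong E_j$ under $\Omega^+$, they differ by a character of $\Omega$. Then
$$\mathrm{tr}(g|E_i)^\nu\det(g|E_j)\equiv\mathrm{tr}(g|E_j)^\nu\det(g|E_i).$$
For Frobenius elements, both sides are elements of $F$ independent of $p$. If the congruence holds for infinitely many $p$, it is an equality. By Chebotarev it then holds on an $\ell$-adic image. So $E_i\cong E_j$ under $\mathfrak c_\ell$, and (i) finishes the proof of (ii).

For every $p$, the group $\Theta\cap C_p$ has Lie algebra containing $\mathfrak c_p$. By (i) and the density theorem, $\mathfrak c_p$ and $\mathfrak h$ generate the same non-unital $\mathbb Q_p$-algebra. This gives part 2 at any single prime.

For large $p$, perfectness shows that the reduction of $\Theta\cap C_p$ contains $\Omega^+$. Its elements of order $p$ lift to topologically unipotent elements $u$, and $u-1$ is an integral polynomial in $\log u$ without constant term. By (ii) and Nakayama's lemma, after extending scalars these logarithms generate the product of the integral endomorphism rings of the distinct nontrivial $\mathfrak h$-modules $E_i$. This product contains $\mathfrak h_{\mathbb Z_p}$. ∎

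## 6. Proof of Theorem A

**Step 0: reductions.** A weakly special subvariety through a point of $\Sigma$ is the image of an orbit $N(\mathbb R)^+U_N(\mathbb C)y$, with $y$ above $\Sigma$. The rational translates of $y$ are Zariski dense in it. Adding them to $\Sigma$ changes neither the rank nor hypothesis (b). So it suffices to show that an irreducible $V$ in which $\Sigma$ is dense is weakly special.

The hypotheses pass to subdata and quotients. By (Q2), it therefore suffices to prove that **if $\Sigma\subset V^\circ$, then $\Sigma$ is finite**. Below, $y$ ranges over the points of $\mathcal D$ above $\Sigma$, and constants are independent of $y$.

In case (a), let $G_1$ be a group of Hodge type with the same adjoint datum as $G$. Replace $P$ by the generic Mumford–Tate group of $\mathcal D$ in $P\times G_1$. This changes $P^{\rm der}$ only by an isogeny. Now $G$ has a representation $E_1$ of type $\{(-1,0),(0,-1)\}$ on which $\mathrm{Lie}\,G^{\rm der}$ acts faithfully. In case (b), put $E_1=0$. Let $E=E_1\oplus W/U$.

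Choose a tuple $s=(y_1,\dots,y_j)$ for which $\dim P_s^{\rm der}$ is maximal. Adding further points gives isogenies of bounded total degree onto $P_s^{\rm der}$. So after enlarging $s$, the group $Q=\mathrm{MT}(s,y)$ satisfies $Q^{\rm der}\cong P_s^{\rm der}$ for every $y$. This gives homomorphisms
$$\phi_y:P_s^{\rm der}\to\mathrm{MT}(y)\subset P.$$

There are only finitely many $\mathfrak h_{\mathbb C}$-modules of a given dimension. Enlarging $s$ again, we may assume that $E$, viewed as an $\mathfrak h_{\mathbb C}$-module through any $\phi_y$, occurs in $E_s=E^j$. In case (b), $H=1$. So §5 applies in both cases. Take $k$ so that $V^\circ$ is also defined over it.

The map $Q\to P_s\times Q^{\rm ab}$ is injective, hence so is the induced map of Shimura varieties at infinite level. This gives the following rule.

**(∗)** Suppose $\sigma\in\mathrm{Gal}_k$ fixes the reflex field of $Q$. Suppose $q\in Q(\mathbb A_f)$ lifts $\rho(\sigma)$ and induces the action of $\sigma$ on the Shimura variety of $Q^{\rm ab}$. Then $\sigma[y]=[y,\mathrm{pr}_P(q)]$.

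Splitting fields of tori in $P_s\times P$ have bounded degree. Let $J$ be the factorial of such a bound. Commutators of $J$-th powers act trivially on the maximal abelian extensions of these fields. By (∗),
$$[y,\phi_y(\theta)]\in V^\circ\quad\text{for all }\theta\in\Theta.\tag{4}$$

**Step 1: the maps $d\phi_y$ have bounded denominators.** (Richard and Yafaev use $p$-adic exponentials in a related way.) By Cayley–Hamilton, there is an integer $m$ depending only on $n$ with the following property. If $g$ is the $m$-th power of a topologically unipotent element of $\mathrm{GL}_n(\mathbb Q_p)$, then for all $i\in\mathbb Z$,
$$\log g^i\in m^{-1}\mathbb Z_p[g^i],\qquad g^i\in m^{-1}\mathbb Z_p[\log g].$$

Take $g=\phi_y(\theta)^m$, with $\theta\in\Theta\cap P_s(\mathbb Q_p)$ topologically unipotent. Let $p^a$ be the order of $g$ modulo $K$. Then $mp^a\log g$ is integral, so every $g^i$ has denominator $\ll p^{an}$.

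The $p^a$ points $[y,g^i]$ are distinct. Indeed, suppose $\gamma\in P(\mathbb Q)$ fixes $y$ and $\gamma g^i\in g^{i'}K$. Then $\gamma$ centralises $\mathrm{MT}(y)$, so it commutes with $g$ and lies in a compact subgroup of $P(\mathbb A_f)$. Since it fixes $y$, it has finite order. It also lies in one of the torsion-free groups $K_3$, $K_5$. So $\gamma=1$.

By (4) and Lemma 4, $p^a$ is bounded. Hence there is an integer $m_1$ such that $m_1d\phi_y(\mathfrak u_p)$ is integral for all $p$ and $y$. Proposition 5(1) now bounds the denominators of $d\phi_y$ on $\mathrm{Lie}W_s$.

It remains to treat $\mathfrak h$ in case (a). Let $\mathfrak n\subset\mathrm{Lie}P$ be the preimage of the span of the weight cocharacter in $\mathrm{Lie}\,G$. Then $\mathrm{Lie}P^{\rm der}$ acts faithfully on $E_1\oplus\mathfrak n$. Under $d\phi_y(\mathfrak h)$, every nontrivial constituent of this module occurs in $E_s$. So the polynomial identities without constant term supplied by Proposition 5(2) also hold on $E_1\oplus\mathfrak n$. They show that $d\phi_y|_{\mathfrak h}$ is integral outside a fixed finite set of primes, and has bounded denominator at each of those.

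Consequently, after shrinking $K_s$ and enlarging $k$,
$$\phi_y\big(K_s\cap P_s^{\rm der}(\mathbb A_f)\big)\subset K\quad\text{for all }y.\tag{5}$$
At finitely many primes this follows from the exponential map. At the others, $P_s^{\rm der}(\overline{\mathbb Z}_p)$ is generated by exponentials of integral nilpotent elements, and these have integral images.

**Step 2: the CM part is bounded.** Fix a special point $c$ in the domain of $P_s$ which factors through $G_s$. The domains of $Q$ and $P_s$ are isomorphic, so $c$ lifts to a special point $(c,y_c)$. Note that $y_c$ factors through $\mathrm{MT}(y)$. Let $d$ be the degree of $[y_c]$ over $k$. We show that $d$ is bounded.

Let $L_0$ be a fixed totally imaginary Galois number field splitting $\mathrm{MT}(c)$. Let $L$ be its compositum with the splitting field of $\mathrm{MT}(y_c)$. Then $L$ has bounded degree, and $|\mathrm{disc}L|\ll d^{O(1)}$ by (Q4).

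Let $r_0$ and $r$ be the reciprocity maps of $c$ over $L_0$ and of $y_c$ over $L$. Fix a compact open group $\mathcal U_0$ of finite ideles of $L_0$ with $r_0(\mathcal U_0)\subset K_s$. Let $\mathcal U$ be its preimage under $\mathrm N=\mathrm N_{L/L_0}$.

The index of $L^\times\mathcal U$ in the finite ideles of $L$ is at most the product of three numbers:

- the index of $L_0^\times\mathcal U_0$, which is fixed;
- $[\mathcal U_0:\mathrm N\,\mathcal U]$, which is at most $O(1)^{\omega(\mathrm{disc}L)}$ by local class field theory, where $\omega$ counts prime factors;
- the number of elements of $L_0^\times/\mathrm NL^\times$ that are norms at all finite places, which is bounded in terms of $\mathrm{Gal}(L/L_0)$ by Tate's theorem.

So the index is $O_\epsilon(d^\epsilon)$. Let $\mathcal G$ be the group of $\sigma\in\mathrm{Gal}_{kL}$ which act on $L^{\rm ab}$ as the Artin symbol of some $a\in\mathcal U$. Then the $\mathcal G$-orbit of $[y_c]$ has $\gg d^{1/2}$ elements.

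Take such $\sigma$ and $a$. The images of $\rho(\sigma)$ and $r_0(\mathrm Na)$ in $P_s^{\rm ab}(\mathbb A_f)$ differ by a rational element of the image of $K_s$, which is trivial since $K_s$ is small. So $\rho(\sigma)=r_0(\mathrm Na)\delta$ with $\delta\in K_s\cap P_s^{\rm der}(\mathbb A_f)$. Apply (∗) to $q=(r_0(\mathrm Na)\delta,\ r(a)\phi_y(\delta))$ and use (5). Together with reciprocity for $y_c$, this gives
$$\sigma[y]=[y,r(a)],\qquad\sigma[y_c]=[y_c,r(a)].$$
A rational element fixing $y$ centralises $\mathrm{MT}(y)$, and so fixes $y_c$. Hence $\sigma[y]=[y]$ implies $\sigma[y_c]=[y_c]$. So the $\mathcal G$-orbit of $[y]$ also has $\gg d^{1/2}$ elements.

The ideal of $a$ has relative norm $1$, so it has the form $\prod_\tau\mathfrak b_\tau^{1-\tau}$, with $\tau\in\mathrm{Gal}(L/L_0)$. By Minkowski's bound we may replace each $\mathfrak b_\tau$ by an equivalent integral ideal of norm $\le|\mathrm{disc}L|^{1/2}$. This multiplies $a$ by an element of $L^\times$ of norm $1$, and does not change $\sigma$.

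The spectral projectors of $\mu_{y_c}$ have denominators $\ll d^{O(1)}$ by (Q4). Therefore so do $r(a)^{\pm1}$. Lemma 4 gives $d^{1/2}\ll_\epsilon d^\epsilon$, so $d$ is bounded. By (Q4) and Northcott's theorem, the points $[y_c]$ form a finite set.

**Step 3: a single fibre.** Partitioning $\Sigma$ into finitely many parts and choosing lifts, we may assume that $y_c$ is fixed.

The map $d\phi_y|_{\mathfrak h}$ intertwines $c$ and $y_c$. So it lands in the Levi subalgebra centralising the weight of $y_c$, and it commutes with the Cartan involutions. Its norm is then determined by the pullback of the Killing form, for which there are finitely many possibilities. Its denominators are bounded by Step 1. So there are only finitely many maps $\phi_y|_H$, and we may assume that $\phi_y|_H$ is fixed.

Choose $h\in H(\mathbb R)^+$ such that $s_0=hc$ lies in the same fibre $X_s$ as $s$ over the pure base. Then $y_0=\phi_y(h)y_c$ is independent of $y$. Let $X$ be the fibre of $\pi$ through $[y_0]$. By (5), $\phi_y$ induces a morphism $f_y:X_s\to X$ with
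$$f_y([s_0])=[y_0],\qquad f_y([s])=[y].$$

With the base points $[s_0]$ and $[y_0]$, the varieties $X_s$ and $X$ are rigidified torus torsors over abelian varieties. The map $f_y$ consists of a homomorphism $\alpha$ of abelian varieties, a homomorphism $\nu$ of tori, and an isomorphism of rigidified torsors $\nu_*X_s\cong\alpha^*X$.

Choose a finitely generated normal ring $R$ over which the two torsors, the points $[s],[s_0],[y_0]$ and all homomorphisms $\alpha$ are defined. The Picard scheme is separated, and rigidified line bundles have no nontrivial automorphisms. So every $f_y$ is defined over $R$. Thus $\Sigma$ is an integral subset of $X$. By Theorem B, its Zariski closure is a finite union of homogeneous subvarieties $Z\subset V$.

The components of the preimage of such a $Z$ in $\mathcal D$ are algebraic. Indeed, in algebraic coordinates $(z,u)$ on the fibre, the deck transformations are affine. Modulo $\mathrm{Lie}\,T'$, a component is the graph of a holomorphic function $f$ on an affine subspace, with $f(z+\gamma)-f(z)$ affine for all $\gamma$ in a lattice. The second derivatives of $f$ are periodic, hence constant, so $f$ is a polynomial.

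Each $Z$ meets $V^\circ$, so by (Q1) it is a point. Hence $\Sigma$ is finite. ∎
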